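\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{\textbf{Global dispersive decay for the Benjamin--Ono equation with localized initial data and applications to the long time asymptotics}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
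\maketitle

\begin{abstract}
In this paper, we prove that a solution of the Benjamin--Ono equation on the line with $\jx^\delta u_0\in L^1\cap L^2$ for some $\delta>0$ is a finite sum of solitons plus a remainder bounded by $Ct^{-1/2}$, uniformly in space and for all $t>0$. We assume no smallness, no smoothness and no spectral condition. For $\jx u_0\in L^2$, the remainder obeys at all times $t\geq1$ the weighted decay that Ifrim and Tataru obtained for small data on an exponentially long interval. This proves the pointwise form of their conjecture. We also compute the leading term of the remainder. The main step is an $L^1\to L^\infty$ estimate for the operator appearing in G\'erard's explicit formula.
\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{The Benjamin--Ono equation}
Long internal waves in a deep stratified fluid are modelled by the Benjamin--Ono equation \cite{Be,On}. We study its Cauchy problem on the line,
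\begin{equation}\label{BO}
\partial_tu=\partial_x\left(|D|u-u^2\right),\qquad u(0,x)=u_0(x),\qquad D:=-i\partial_x,
\end{equation}
with $u$ real valued. It is globally well-posed in the space $L^2_r(\R)$ of real square integrable functions \cite{IK}, and the $L^2$ norm is conserved. Since $u(-t,-x)$ is also a solution, we only consider $t>0$.

Equation \eqref{BO} has the soliton solutions
\[
R_p\Big(x-\frac{t}{\Im p}\Big),\qquad R_p(x):=\frac{2\Im p}{|x+p|^2},\qquad p\in\C_+:=\{\Im z>0\}.
\]
Localized solutions of the linearized equation decay like $t^{-1/2}$, which is too slow to treat the quadratic term as a perturbation. Nevertheless, M. Ifrim and D. Tataru showed that this decay persists for a very long time. Let $H$ be the Hilbert transform, $\jx=(1+x^2)^{1/2}$ and $x_+=\max(x,0)$.

\begin{theorem}[\cite{IT}]
There are $c,C>0$ such that, if $\|\jx u_0\|_{L^2}\leq\eps$ and $\eps$ is small, then
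\begin{equation}\label{IT}
|u(t,x)|+|Hu(t,x)|\leq C\eps\,t^{-1/2}\big\langle x_+/\sqrt t\big\rangle^{-1/2}
\end{equation}
for $1\leq t\leq \ee^{c/\eps}$.
\end{theorem}

A small soliton may emerge on this time scale. Ifrim and Tataru conjectured that every such solution is either dispersive, or resolves into one soliton and a dispersive part. Our purpose is to prove this with the decay in \eqref{IT} as the meaning of ``dispersive'', and to remove the smallness assumption. We first recall the integrable structure needed to state the results.

\subsection{The Lax operator and the explicit formula}
We write $\hat f(\xi)=\int \ee^{-ix\xi}f\,dx$, $\langle f,g\rangle=\int f\bar g\,dx$ and $\|f\|=\|f\|_{L^2}$. Let $\Pi$ be the orthogonal projector onto the Hardy space $L^2_+=\{f\in L^2:\operatorname{supp}\hat f\subset[0,\infty)\}$, so that $2\Pi f=f+iHf$. Every $f\in L^2_+$ extends holomorphically to $\C_+$ by
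\[
f(z)=\langle f,k_z\rangle,\qquad \widehat{k_z}(\xi)=\ee^{-i\bar z\xi}\mathbf 1_{\xi>0}.
\]
Pointwise statements on the real line are understood almost everywhere.

For $u\in L^2_r$, the Lax operator is $L_u=D-T_u$, where $T_uf=\Pi(uf)$. It is self-adjoint and bounded below on $L^2_+$, with domain $H^1_+=H^1\cap L^2_+$. Since $T_u(D+1)^{-1}$ is Hilbert--Schmidt, its essential spectrum is $[0,\infty)$. We also set
\[
\widehat{Gf}=i\frac{d\hat f}{d\xi}\ \text{ on }(0,\infty),\qquad \Dom(G)=\{f\in L^2_+:\hat f\in H^1(0,\infty)\},
\]
and $I_+(f)=\hat f(0^+)$ whenever this limit exists. The operator $G-2tD=\ee^{-itD^2}G\ee^{itD^2}$ has the domain $\mathcal D_t=\ee^{-itD^2}\Dom(G)$, which contains $\Dom(G)\cap H^1_+$.

P. G\'erard \cite{Ge} found an explicit formula for the solution of \eqref{BO}. X. Chen \cite{Ch} extended it to $L^2_r$ by viewing $T_{u_0}$ as a perturbation of $G-2tD$, controlled through the dispersive estimate for $\ee^{itD^2}$. We use their results in the following form, see Theorem 1.2, Section 2, and Lemma 3.1 with its proof in \cite{Ch}.

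\begin{theorem}[\cite{Ge}, \cite{Ch}]\label{thm:EF}
Let $u_0\in L^2_r$ and $t>0$. Then $\mathcal D_t\subset L^\infty$, and $G-2tL_{u_0}-z:\mathcal D_t\to L^2_+$ is bijective for every $z\in\C_+$. The formula
\[
\Omega_tf(z):=\frac1{2i\pi}I_+\left((G-2tL_{u_0}-z)^{-1}f\right)
\]
defines a contraction of $L^2_+$, and $\Pi u(t)=\Omega_t\Pi u_0$. If $u_0\in H^2$, then $\Omega_t$ is unitary and $\Omega_tL_{u_0}=L_{u(t)}\Omega_t$. If real data $u_0^n\in H^2$ tend to $u_0$ in $L^2$, the corresponding operators tend to $\Omega_t$ in the weak operator topology.
\end{theorem}

\subsection{Dispersive decay}
For $\delta>0$, let $X_\delta$ be the space with norm
\[
\|f\|_{X_\delta}=\|\jx^\delta f\|_{L^1}+\|\jx^\delta f\|_{L^2}.
\]
If $\jx^su_0\in L^2$ for some $s>1/2$, then $u_0\in X_\delta$ for small $\delta$. The spaces decrease with $\delta$, so we always assume $0<\delta\leq1/4$.

\begin{theorem}\label{thm:main}
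Let $u_0\in X_\delta$ be real valued. Then $L_{u_0}$ has finitely many negative eigenvalues $\lambda_1<\dots<\lambda_N$, all simple. Let $\varphi_j$ be normalized eigenfunctions and $p_j=-\langle G\varphi_j,\varphi_j\rangle$. Then $\Im p_j=1/(2|\lambda_j|)$, and
\[
v(t,x):=u(t,x)-\sum_{j=1}^NR_{p_j}(x+2\lambda_jt)
\]
satisfies
\begin{equation}\label{decay}
\|v(t)\|_{L^\infty}+\|Hv(t)\|_{L^\infty}\leq Ct^{-1/2},\qquad\forall t>0.
\end{equation}
If $\jx u_0\in L^2$, then moreover
\begin{equation}\label{wdecay}
|v(t,x)|+|Hv(t,x)|\leq Ct^{-1/2}\big\langle x_+/\sqrt t\big\rangle^{-1/2},\qquad\forall t\geq1.
\end{equation}
The constant $C$ depends on $u_0$.
\end{theorem}

We deduce this from a linear estimate. Let $P_c$ be the orthogonal projector of $L^2_+$ onto $\{\varphi_1,\dots,\varphi_N\}^\perp$.

\begin{theorem}\label{thm:disp}
Let $u_0\in X_\delta$ be real valued. There is $C>0$ such that
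\[
\|\Omega_tP_c\Pi f\|_{L^\infty}\leq Ct^{-1/2}\|f\|_{L^1},\qquad\forall t>0,\quad\forall f\in L^1\cap L^2.
\]
\end{theorem}

\begin{remark}
L. Gassot, P. G\'erard and P. D. Miller \cite{GGM1} proved soliton resolution in $H^1$, without a rate, when $u_0,xu_0\in H^1$ and $x^2u_0\in\R+L^2$. Other classes of data, which may carry infinitely many solitons, are treated in \cite{GG,PT1,PT2}, and \cite{PT2} includes remainder estimates. Pointwise rates for rational data are given in \cite{GGM3}, see also \cite{BGGM}. To our knowledge, \eqref{decay} was not known for any class defined by decay and regularity alone, even for small data in $C_c^\infty$.
\end{remark}

\begin{remark}
For the continuum Calogero--Moser models with small mass, R. Killip, T. Laurens, J. Murphy and M. Vi\c{s}an \cite{KLMV} obtained $t^{-1/2}$ decay by summing the Born series of the explicit formula. They point out that such decay can fail for \eqref{BO} with arbitrarily small data, because of the eigenvalue found in \cite{PS}. In our setting, the free resolvent diverges logarithmically at low energy, as for Schr\"odinger operators in the plane \cite{Sc,EG}. We isolate this divergence, which has rank one, and invert it exactly.
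\end{remark}

\subsection{Long time asymptotics}
For $\lambda>0$, the Jost function $\psi_\lambda$ is the unique bounded solution of
\[
\psi_\lambda=\ee^{i\lambda x}+(D-\lambda-i0)^{-1}\Pi(u_0\psi_\lambda),
\]
see \cite{Wu2} and Lemma \ref{lem:Jost}. We set $\beta(\lambda)=\int u_0\overline{\psi_\lambda}\,dx$ for $\lambda>0$ and $\beta(\lambda)=0$ for $\lambda\leq0$. We also define
\[
K(w):=\frac1{2\pi}\int_0^\infty \ee^{i\xi^2+iw\xi}\,d\xi,\qquad g(x):=-\frac1{2\pi}\log|x|+\frac i4\operatorname{sgn}x .
\]
We call $u_0$ \emph{resonant} if some $h\in L^\infty$ satisfies $h=1+g*(u_0h)$ and $\int u_0h=0$. This corresponds to the nongeneric case of scattering theory \cite{KM,Wu2}.

\begin{theorem}\label{thm:asy}
Let $u_0\in X_\delta$ be real valued. Then $\beta$ is continuous on $\R$ and tends to $0$ at infinity. As $t\to+\infty$, uniformly in $x\in\R$,
\begin{equation}\label{asy}
\Pi v(t,x)=\frac{\ee^{i\pi/4}}{\sqrt{4\pi t}}\,\ee^{-\frac{ix^2}{4t}}\beta\Big(-\frac x{2t}\Big)+o(t^{-1/2}).
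\end{equation}
In particular,
\begin{equation}\label{lim}
\lim_{t\to+\infty}\sqrt t\,\|v(t)\|_{L^\infty}=\pi^{-1/2}\|\beta\|_{L^\infty}.
\end{equation}
Fix $A>0$. If $u_0$ is not resonant, then uniformly for $|x|\leq A\sqrt t$,
\begin{equation}\label{selfsim}
\Pi u(t,x)=-\frac{4\pi}{\sqrt t\,\log t}\,K\Big(\frac x{\sqrt t}\Big)+O\Big(\frac1{\sqrt t\,(\log t)^2}\Big).
\end{equation}
If $u_0$ is resonant, then $\Pi u(t,x)=O(t^{-1/2-\delta/8})$ in the same region.
\end{theorem}

\begin{remark}
By \eqref{lim}, the rate in \eqref{decay} is optimal unless $\beta=0$. For the data considered in \cite{GGM1}, a version of \eqref{asy} in the sense of weak convergence in $x/t$ is proved there, and $\beta=0$ only for multisolitons. The universal profile in the region $x=O(\sqrt t)$ was found in \cite{GGM2} for generic rational data.
\end{remark}

For small data we can also decide whether the factor $\eps$ in \eqref{IT} survives.

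\begin{corollary}\label{cor:small}
There are absolute constants $\eps_0,C>0$ such that, if $u_0$ is real valued and $\|\jx u_0\|\leq\eps\leq\eps_0$, then $N\leq1$ and the following holds.
\begin{enumerate}
\item If $N=0$, then \eqref{IT} holds for all $t\geq1$.
\item If $N=1$, then \eqref{wdecay} holds, but $\lim_{t\to+\infty}\sqrt t\,\|v(t)\|_{L^\infty}\geq1$.
\end{enumerate}
The first case occurs if $\int u_0<-C\eps^2$, and the second if $\int u_0>C\eps^2$.
\end{corollary}

\subsection{Oscillatory integrals}
We need the van der Corput lemma and the Stein--Wainger bound for quadratic phases.

\begin{theorem}[\cite{St}, \cite{SW}]\label{thm:osc}
There is an absolute constant $C$ such that, for every real polynomial $P$ of degree at most $2$, every bounded interval $I$ and every $d>0$,
\[
\Big|\int_I\ee^{iP(s)}ds\Big|\leq C\min\Big(|P''|^{-1/2},\big(\inf_I|P'|\big)^{-1}\Big),\qquad
\Big|\mathrm{p.v.}\!\int_{-d}^d\ee^{iP(s)}\frac{ds}s\Big|\leq C.
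\]
\end{theorem}

By integration by parts, the first bound tolerates a monotone amplitude with values in $[0,1]$. The function $K$ extends to an entire function, with $2K'+iwK=-1/(2\pi)$ and
\begin{equation}\label{Kfull}
K(w)+K(-w)=(4\pi)^{-1/2}\ee^{i\pi/4}\ee^{-iw^2/4}.
\end{equation}
Theorem \ref{thm:osc} and the differential equation give
\begin{equation}\label{K}
|K(w)|\leq\frac C{1+(\Re w)_+},\qquad|K'(w)|\leq C(1+|w|),\qquad\Im w\geq0.
\end{equation}

\subsection{Structure of the paper}
In Section \ref{sec:disp}, we turn the perturbation argument of \cite{Ch} into an integral equation for the kernel of $\Omega_t$, and we estimate its solution uniformly in $t$ and $z$. This proves Theorem \ref{thm:disp}. In Section \ref{sec:decay}, we extract the solitons and prove Theorem \ref{thm:main}. Section \ref{sec:asy} contains the proofs of Theorem \ref{thm:asy} and Corollary \ref{cor:small}, and Section \ref{sec:final} lists some open problems. The estimates on the free resolvent are proved in the appendix.

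\section{Proof of the dispersive estimate}\label{sec:disp}
We fix a real valued $u_0\in X_\delta$ and set
\[
L=L_{u_0},\qquad\theta=\delta/4,\qquad X=X_{\delta/2},\qquad Y=\jx^{\delta/2}L^\infty .
\]
Multiplication by $u_0$ is bounded from $Y$ to $X$. Unless stated otherwise, constants may depend on $u_0$ and $\delta$. By the definition of $\Omega_t$,
\begin{equation}\label{basic}
\Omega_t\left[(G-2tL-z)h\right](z)=\frac{I_+(h)}{2i\pi},\qquad\forall h\in\mathcal D_t,\quad\forall z\in\C_+.
\end{equation}

\begin{lemma}\label{lem:H1}
The operators $\Omega_t$ and $\Omega_t^*$ are bounded on $H^1_+$ uniformly in $t$, and
\begin{equation}\label{sob}
\sup_{z\in\C_+}|\Omega_tf(z)|\leq C\|f\|^{1/2}\|f\|_{H^1}^{1/2}.
\end{equation}
The constants depend only on an upper bound for $\|u_0\|$.
\end{lemma}

\begin{proof}
Since $\|T_uf\|\leq\|u\|\,\|f\|^{1/2}\|Df\|^{1/2}$, the norms $\|f\|_{H^1}$ and $\|L_{u(t)}f\|+\|f\|$ are equivalent uniformly in $t$. The first assertion follows from Theorem \ref{thm:EF} for $u_0\in H^2$, and then in general by weak limits. The Sobolev inequality gives \eqref{sob}.
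\end{proof}

\subsection{Eigenfunctions of the Lax operator}
Identity \eqref{Wu} below is due to Y. Wu \cite{Wu1}, see \cite{BKV} for rough potentials. We include a proof because we also need it at $\lambda=0$.

\begin{lemma}\label{lem:comm}
Let $h\in H^1_+$ and $\lambda\in\R\setminus\{0\}$ satisfy $(L-\lambda)h=f\in\Dom(G)$. Then
\begin{equation}\label{Iplus}
-\lambda I_+(h)=I_+(f)+\langle h,\Pi u_0\rangle .
\end{equation}
If $f=0$, then
\begin{equation}\label{Wu}
2\pi\|h\|^2=I_+(h)\langle\Pi u_0,h\rangle=-\lambda|I_+(h)|^2.
\end{equation}
Thus $L$ has no positive eigenvalue, and its negative eigenvalues are simple. Finally, for any $f\in\Dom(G)$, if $\lambda<0$ then $h\in\Dom(G)$, $Gh\in H^1_+$ and
\begin{equation}\label{comm}
(L-\lambda)Gh=Gf-ih+\frac i{2\pi}I_+(h)\Pi u_0.
\end{equation}
\end{lemma}

\begin{proof}
On $(0,\infty)$ we have $(\xi-\lambda)\hat h=\hat f+\widehat{u_0h}$, with $u_0h\in L^1$. Hence $\hat h$ is continuous near $0^+$, and \eqref{Iplus} holds. For $\eta>0$, we set $S_\eta h=\Pi(\ee^{-i\eta x}h)$, $G_\eta=i(S_\eta-\Id)/\eta$ and
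\[
b_\eta(x):=\frac{\ee^{-i\eta x}h-S_\eta h}{\eta}=\frac1{2\pi\eta}\int_0^\eta \ee^{i(\xi-\eta)x}\hat h(\xi)\,d\xi .
\]
We have $S_\eta Dh=(D+\eta)S_\eta h$ and $S_\eta T_{u_0}h=T_{u_0}S_\eta h+\eta\Pi(u_0b_\eta)$. Therefore
\begin{equation}\label{diffq}
(L-\lambda)G_\eta h=G_\eta f-iS_\eta h+i\Pi(u_0b_\eta).
\end{equation}
If $f=0$, the inner product with $h$ gives
\begin{equation}\label{Wueta}
\langle S_\eta h,h\rangle=\int u_0b_\eta\bar h\,dx=\frac1{2\pi\eta}\int_0^\eta\hat h(\xi)\,\overline{\widehat{u_0h}(\xi-\eta)}\,d\xi .
\end{equation}
Identities \eqref{diffq} and \eqref{Wueta} are also valid for $\lambda=0$. For $\lambda\neq0$, the functions $b_\eta$ are uniformly bounded and tend pointwise to $I_+(h)/2\pi$ as $\eta\to0$. This proves \eqref{Wu}. In particular, $I_+$ is injective on each eigenspace, which gives simplicity.

The right side of \eqref{diffq} tends in $L^2$ to the right side of \eqref{comm}. If $\lambda<0$ is in the resolvent set, then $G_\eta h$ converges in $H^1$, and we are done. Otherwise $\lambda$ is an isolated simple eigenvalue, with eigenfunction $\varphi$. We write $G_\eta h=c_\eta\varphi+h_\eta$ with $h_\eta\perp\varphi$, and $h_\eta$ converges in $H^1$. Choose $\chi$ with $\hat\chi\in C_c^\infty(0,\infty)$ and $\langle\varphi,\chi\rangle\neq0$. Since $\langle G_\eta h,\chi\rangle$ converges, so does $c_\eta$. Hence $G_\eta h$ converges in $H^1$ in this case too.
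\end{proof}

Let $\varphi$ be a normalized eigenfunction with eigenvalue $\lambda<0$, and let $p=-\langle G\varphi,\varphi\rangle$. Integration by parts gives
\begin{equation}\label{ibp}
\langle Gf_1,f_2\rangle-\langle f_1,Gf_2\rangle=-\frac i{2\pi}I_+(f_1)\overline{I_+(f_2)},
\end{equation}
so $\Im p=1/(2|\lambda|)$ by \eqref{Wu}. Taking $h=\varphi$ in \eqref{basic} and using \eqref{sob}, we get
\begin{equation}\label{sol}
\Omega_t\varphi(z)=\frac{\frac i{2\pi}I_+(\varphi)+\Omega_t(G\varphi+p\varphi)(z)}{z+2t\lambda+p},\qquad
|\Omega_t\varphi(z)|\leq\frac C{1+|z+2t\lambda|}.
\end{equation}
We also have
\begin{equation}\label{PiL1}
\varphi,\ G\varphi\in\Pi(L^1\cap L^2).
\end{equation}
Indeed, $(|D|-\lambda)^{-1}=\int_0^\infty \ee^{\lambda s}\ee^{-s|D|}ds$ is bounded on $L^1\cap L^2$, and $\varphi=\Pi(|D|-\lambda)^{-1}(u_0\varphi)$. The same argument then applies to $G\varphi$, by \eqref{comm}.

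The next lemma excludes generalized eigenfunctions at $\lambda\geq0$. It uses a bootstrap of Agmon type \cite{Ag}, as in \cite{Wu2}.

\begin{lemma}\label{lem:noemb}
Let $\lambda\geq0$, $h\in Y$ and $F=u_0h$. Assume that $\hat F(\lambda)=0$ and that $\hat h$ is the integrable function $\mathbf 1_{\xi>0}\hat F(\xi)/(\xi-\lambda)$. Then $h=0$.
\end{lemma}

\begin{proof}
Suppose that $F\in X_s$ with $0<s\leq1/2$, which is true for $s=\delta/2$. Then $\hat F(\cdot+\eta)-\hat F=O(|\eta|^s)$ in $L^\infty\cap L^2$, and $|\hat F(\xi)|\leq C|\xi-\lambda|^s$. For small $\eta>0$, it follows that
\[
\|\hat h(\cdot+\eta)-\hat h\|_{L^1}\leq C\eta^s\log(1/\eta).
\]
Here we use the pointwise bounds on the regions $|\xi-\lambda|\leq2\eta$ and $2\eta\leq|\xi-\lambda|\leq1$, and the Cauchy--Schwarz inequality on $|\xi-\lambda|\geq1$. When $\lambda>0$, the jump at $\xi=0$ contributes $O(\eta)$. Taking $\eta=\pi/|x|$, we obtain $|h(x)|\leq C\jx^{-s}\log(2+|x|)$, so that $F\in X_{s+\delta/2}$.

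After finitely many steps, $F\in X_s$ with $1/2<s<1$. Then $h\in H^1_+$ and $Lh=\lambda h$. If $\lambda>0$, Lemma \ref{lem:comm} gives $h=0$. If $\lambda=0$, the right side of \eqref{Wueta} is $O(\eta^{2s-1})$, while the left side tends to $\|h\|^2$.
\end{proof}

\subsection{The integral equation}
For $t>0$ and $z\in\C_+$, we define
\[
e:=\Omega_t^*k_z\in H^1_+,\qquad e^0(x):=\ee^{-itD^2}k_z(x)=\frac1{\sqrt t}\,\overline{K\Big(\frac{z-x}{\sqrt t}\Big)}.
\]
Then $\|e^0\|_{L^\infty}\leq Ct^{-1/2}$, and
\begin{equation}\label{rep}
\Omega_tf(z)=\langle f,e\rangle,\qquad\overline{\Pi u(t,z)}=\int u_0e\,dx .
\end{equation}
The free resolvent $\mathcal R=(G-2tD-z)^{-1}$ is given by
\[
\widehat{\mathcal Rf}(\xi)=i\int_\xi^\infty \ee^{it(\eta^2-\xi^2)+iz(\eta-\xi)}\hat f(\eta)\,d\eta .
\]
Taking $h=\mathcal Rf$ in \eqref{basic}, we find $\langle f+2tT_{u_0}\mathcal Rf,e\rangle=\langle f,e^0\rangle$ for every $f\in L^2_+$. This means that
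\begin{equation}\label{LS}
e=e^0+M(u_0e),\qquad M:=-2t\mathcal R^*\Pi .
\end{equation}
For $F\in L^2$ and $\xi>0$,
\begin{equation}\label{Mhat}
\widehat{MF}(\xi)=2it\int_0^\xi \ee^{-it(\xi^2-\eta^2)-i\bar z(\xi-\eta)}\hat F(\eta)\,d\eta .
\end{equation}
We introduce
\[
a=\frac1{4t},\qquad\zeta=-\frac{\bar z}{2t},\qquad\mu=\sqrt a+|\zeta|,\qquad E_{a,\zeta}(r)=\ee^{-iar^2+i\zeta r}.
\]
The substitution $r=2t(\xi-\eta)$ in \eqref{Mhat} gives
\begin{equation}\label{Mphys}
MF(x)=i\int_0^\infty E_{a,\zeta+2ax}(r)\,\Pi F(x-r)\,dr=\int_\R M_{a,\zeta}(x,y)F(y)\,dy,
\end{equation}
where, by the Cauchy formula for $\Pi$,
\begin{equation}\label{Phi}
M_{a,\zeta}(x,y)=\Phi_{a,\zeta+2ax}(x-y),\qquad\Phi_{a,\zeta}(d):=\frac1{2\pi}\int_0^\infty\frac{E_{a,\zeta}(r)}{r-d-i0}\,dr .
\end{equation}
Expanding $\Pi F$ as a Fourier integral in \eqref{Mphys} and applying Theorem \ref{thm:osc} in $r$, we get
\begin{equation}\label{MH1}
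\|MF\|_{L^\infty}\leq C\sqrt t\,\|\hat F\|_{L^1}\leq C\sqrt t\,\|F\|_{H^1}.
\end{equation}

We use \eqref{Phi}, as an improper integral, to define $M=M_{a,\zeta}$ for all $a\geq0$ and $\Im\zeta\geq0$ with $\mu>0$. The following lemma is proved in the appendix.

\begin{lemma}\label{lem:kernel}
The following statements hold, with constants depending only on $\delta$.
\begin{enumerate}
\item There is a function $\ell=\ell_{a,\zeta}$ with $0\leq\ell(x)\leq C+\log_+(1/\mu)$ and
\[
|M_{a,\zeta}(x,y)-\ell(x)|\leq C\omega(x,y),\qquad\omega(x,y):=1+\log\jy+\log_+\frac1{|x-y|}.
\]
Consequently,
\begin{equation}\label{M1}
\|MF\|_{L^\infty}\leq C\|F\|_X+\log_+(1/\mu)\Big|\int F\Big|.
\end{equation}
\item For $\mu\leq1$, there is a number $\Gamma=\Gamma(a,\zeta)=\frac1{2\pi}|\log\mu|+O(1)$ such that
\[
|M_{a,\zeta}(x,y)-\Gamma-g(x-y)|\leq C\mu^\theta\jx^{2\theta}\jy^\theta .
\]
For real $\lambda$, $\Gamma(0,\lambda)=-\frac1{2\pi}(\gamma+\log|\lambda|)+\frac i2\mathbf 1_{\lambda>0}$, where $\gamma$ is Euler's constant.
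\item Fix $x\neq y$. Then $M_{a,\zeta}(x,y)$ is continuous in $(a,\zeta)$. If $a\to0$, $\Im\zeta\to0$ and $\lambda=\Re\zeta\to\pm\infty$, then
\[
M_{a,\zeta}(x,y)-i\mathbf 1_{\lambda>0}\mathbf 1_{x>y}\,\ee^{i\lambda(x-y)}\to0 .
\]
\end{enumerate}
\end{lemma}

By \eqref{Mphys}, $M_{0,\zeta}=(D-\zeta)^{-1}\Pi$ for $\Im\zeta>0$. By dominated convergence, this remains true on $X$ for $\zeta<0$, and $M_{0,\lambda}=(D-\lambda-i0)^{-1}\Pi$ for $\lambda>0$. So the stationary scattering problem is the case $t=\infty$ of \eqref{LS}.

\subsection{Low energies}
\begin{lemma}\label{lem:low}
There are $\mu_0\in(0,1/2]$ and numbers $\sigma=\sigma(a,\zeta)$ with the following property. If $\mu\leq\mu_0$, if $h,f\in Y$ satisfy $h=f+M(u_0h)$, and if $f_0\in\C$, then
\begin{align}
\int u_0h&=\sigma f_0+O\big(\|u_0(f-f_0)\|_X\big),\label{low1}\\
\|h\|_{L^\infty}&\leq C\|f\|_{L^\infty}+C|\log\mu|\Big|\int u_0h\Big|.\label{low2}
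\end{align}
If $u_0$ is resonant, then $\sigma=O(\mu^\theta)$. Otherwise $\sigma=-2\pi|\log\mu|^{-1}+O(|\log\mu|^{-2})$.
\end{lemma}

\begin{proof}
As in \cite{Wu2}, we renormalize the zero energy kernel in a non-real way. Let
\[
B_0F=g*F+i\int F .
\]
We have $|g*F(x)|\leq C\log(2+|x|)\|F\|_X$ and $\|g(\cdot+s)-g\|=C|s|^{1/2}$. By the Arzel\`a--Ascoli theorem, $B_0:X\to Y$ is compact.

We claim that $\Id-B_0u_0$ is injective on $Y$. Let $h=B_0F$ with $F=u_0h$. The number $\langle h,F\rangle$ is real, and so is $\langle g*F,F\rangle$ because $g(-x)=\overline{g(x)}$. Hence $\int F=0$. By Lemma \ref{lem:kernel}, $h=\lim_{\kappa\downarrow0}(D+\kappa)^{-1}\Pi F$, so $\hat h=\mathbf 1_{\xi>0}\hat F/\xi$. Lemma \ref{lem:noemb} gives $h=0$.

By the Fredholm alternative, $Q_0=(\Id-B_0u_0)^{-1}$ is bounded on $Y$. Let $m_0=\int u_0Q_01$. Then $u_0$ is resonant if and only if $m_0=0$. Indeed, the function in the definition of a resonance must be $Q_01$, and $g*F$ is bounded when $F\in X$ and $\int F=0$, by \eqref{M1} and the limit above.

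Now set $BF=MF-(\Gamma-i)\int F$. By Lemma \ref{lem:kernel}, $\|B-B_0\|_{X\to Y}\leq C\mu^\theta$. For small $\mu$, the operator $Q=(\Id-Bu_0)^{-1}$ is therefore uniformly bounded on $Y$, and
\[
m:=\int u_0Q1=m_0+O(\mu^\theta).
\]
The equation for $h$ gives
\begin{equation}\label{rank1}
h=Qf+(\Gamma-i)\Big(\int u_0h\Big)Q1,\qquad\Delta\int u_0h=\int u_0Qf,\qquad\Delta:=1-(\Gamma-i)m .
\end{equation}
As $\mu\to0$, we have $\Delta\to1$ if $m_0=0$, and $|\Delta|\to\infty$ if $m_0\neq0$. So $|\Delta|\geq1/2$ for small $\mu$, and $\sigma:=m/\Delta$ has the stated behaviour. Since $Qf=f+QB(u_0f)$, we have $|\int u_0Qf|\leq C\|u_0f\|_X$. Applied to $f-f_0$, this proves \eqref{low1}. The first identity in \eqref{rank1} bounds $\|h\|_Y$ by the right side of \eqref{low2}, and then \eqref{M1} gives \eqref{low2}.
\end{proof}

\begin{corollary}\label{cor:finite}
The operator $L$ has finitely many negative eigenvalues.
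\end{corollary}

\begin{proof}
An eigenfunction with eigenvalue $\lambda<0$ solves $\varphi=M_{0,\lambda}(u_0\varphi)$. Lemma \ref{lem:low} with $f=f_0=0$ excludes $\lambda\in[-\mu_0,0)$. Below $-\mu_0$, the spectrum is discrete and bounded.
\end{proof}

From now on, we decrease $\mu_0$ so that $2\mu_0\leq|\lambda_j|$ for every $j$.

\subsection{Energies away from zero}
\begin{lemma}\label{lem:Jost}
For $\lambda>0$, the operator $\Id-M_{0,\lambda}u_0$ is invertible on $Y$. In particular, $\psi_\lambda$ is well defined.
\end{lemma}

\begin{proof}
By \eqref{M1} and $(D-\lambda)M_{0,\lambda}F=\Pi F$, the operator $M_{0,\lambda}$ maps bounded sets of $X$ to uniformly bounded equicontinuous sets. So $M_{0,\lambda}u_0$ is compact on $Y$. If $h=M_{0,\lambda}F$ with $F=u_0h$, then
\[
0=\Im\langle h,F\rangle=\lim_{\eta\downarrow0}\frac1{2\pi}\int_0^\infty\frac{\eta|\hat F(\xi)|^2}{(\xi-\lambda)^2+\eta^2}\,d\xi=\frac12|\hat F(\lambda)|^2 .
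\]
As $\hat F$ is H\"older continuous, Lemma \ref{lem:noemb} applies and gives $h=0$.
\end{proof}

\begin{lemma}\label{lem:seq}
Let $a_n\to0$, $\Im\zeta_n\to0$ and $\nu_n:=\Re\zeta_n\to\lambda\in[-\infty,+\infty]\setminus\{0\}$. Let $c\in\{0,1\}$, and let $(h_n)$ be a bounded sequence in $L^\infty$ such that
\[
h_n-M_{a_n,\zeta_n}(u_0h_n)-c\,\ee^{i\nu_nx}\to0\quad\text{almost everywhere}.
\]
Then, along a subsequence and almost everywhere:
\begin{enumerate}
\item if $\lambda$ is finite, $h_n\to h$, where $h=c\,\ee^{i\lambda x}+M_{0,\lambda}(u_0h)$;
\item if $\lambda=-\infty$, $\ee^{-i\nu_nx}h_n\to c$;
\item if $\lambda=+\infty$, $\ee^{-i\nu_nx}h_n\to c\exp\big(i\int_{-\infty}^xu_0\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernels are bounded by $C\omega$, and $\sup_x\int\omega(x,y)|u_0(y)|\,dy<\infty$. By dominated convergence, we may replace them by the limiting expressions in Lemma \ref{lem:kernel}. The resulting error is uniformly bounded and tends to $0$ almost everywhere. This proves the second case.

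In the first case, we extract a weak-$*$ limit $h$. Then $M_{0,\lambda}(u_0h_n)\to M_{0,\lambda}(u_0h)$ pointwise, and the claim follows. In the third case, $q_n=\ee^{-i\nu_nx}h_n-c\exp(i\int_{-\infty}^xu_0)$ satisfies
\[
q_n(x)=\eps_n(x)+i\int_{-\infty}^xu_0q_n,
\]
with $\eps_n$ uniformly bounded and tending to $0$ almost everywhere. By Gronwall's lemma, $|q_n|\leq|\eps_n|+\ee^{\|u_0\|_{L^1}}\int|u_0\eps_n|\to0$.
\end{proof}

\begin{lemma}\label{lem:mid}
For every $\mu_1>0$, there are $a_1,C>0$ with the following property. Let $a\leq a_1$, $\Im\zeta\leq2a_1$, $\mu\geq\mu_1$ and $h\in L^\infty$. If $\Re\zeta>0$, or if $h\in\operatorname{Ran}P_c$, then
\[
\|h\|_{L^\infty}\leq C\|h-M(u_0h)\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
Otherwise, we find sequences as in Lemma \ref{lem:seq} with $c=0$, such that $\|h_n\|_{L^\infty}=1$ and $h_n-M_{a_n,\zeta_n}(u_0h_n)\to0$ in $L^\infty$. We claim that $h_n\to0$ almost everywhere along a subsequence. This is clear if $\lambda=\pm\infty$, and it follows from Lemma \ref{lem:Jost} if $0<\lambda<\infty$.

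If $-\infty<\lambda<0$, the limit $h=(D-\lambda)^{-1}\Pi(u_0h)$ belongs to $\ker(L-\lambda)$. By \eqref{PiL1}, $\varphi_j=\Pi\tilde\varphi_j$ with $\tilde\varphi_j\in L^1\cap L^2$. The relations $\langle h_n,\tilde\varphi_j\rangle=0$ pass to the limit. Hence $h\perp\varphi_j$ for every $j$, and $h=0$.

By dominated convergence, $\|u_0h_n\|_X\to0$. Then \eqref{M1} gives $\|h_n\|_{L^\infty}\to0$, a contradiction.
\end{proof}

We can now combine the two regimes.

\begin{proof}[Proof of Theorem \ref{thm:disp}]
Since $\Omega_tP_c\Pi f(z)=\langle f,P_ce\rangle$, it is enough to prove that
\begin{equation}\label{goal}
\|P_ce\|_{L^\infty}\leq Ct^{-1/2},\qquad t>0,\quad0<\Im z\leq1 .
\end{equation}
We recall that $P_ce=e-\sum_j\overline{\Omega_t\varphi_j(z)}\,\varphi_j$, and we distinguish three cases.

\emph{Case 1: $\mu\leq\mu_0$.} By \eqref{K},
\[
|e^0(x)-e^0(0)|\leq Ct^{-1/2}\min(1,\mu\jx^2)\leq Ct^{-1/2}\mu^\theta\jx^{2\theta}.
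\]
We apply Lemma \ref{lem:low} to \eqref{LS} with $f_0=e^0(0)$. In view of \eqref{rep}, this gives
\begin{equation}\label{lowu}
\Pi u(t,z)=\overline{\int u_0e}=\frac{\bar\sigma}{\sqrt t}\,K\Big(\frac z{\sqrt t}\Big)+O\Big(\frac{\mu^\theta}{\sqrt t}\Big)=O\Big(\frac1{\sqrt t\,|\log\mu|}\Big).
\end{equation}
Then \eqref{low2} gives $\|e\|_{L^\infty}\leq Ct^{-1/2}$. In this case $t\geq1$ and $|z|\leq t|\lambda_j|$, so $\Omega_t\varphi_j(z)=O(1/t)$ by \eqref{sol}. This proves \eqref{goal}.

\emph{Case 2: $\mu\geq\mu_0$ and $t\geq T$.} Here $T=1/(4a_1)$, with $a_1$ given by Lemma \ref{lem:mid} for $\mu_1=\mu_0$. Let $\mathcal E_j=G\varphi_j-(\bar z+2t\lambda_j)\varphi_j$. The eigenvalue equation gives
\[
i\hat\varphi_j'-(2t\xi+\bar z)\hat\varphi_j=\widehat{\mathcal E_j}-2t\,\widehat{u_0\varphi_j}\quad\text{on }(0,\infty).
\]
Integrating from $\xi=0$ and comparing with \eqref{Mhat}, we get
\[
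\varphi_j-M(u_0\varphi_j)=I_+(\varphi_j)e^0-\frac1{2t}M\mathcal E_j .
\]
By \eqref{MH1}, the right side is bounded by $Ct^{-1/2}(1+|z+2t\lambda_j|)$. We multiply by $\overline{\Omega_t\varphi_j(z)}$, use \eqref{sol}, and subtract from \eqref{LS}. This yields
\[
\|P_ce-M(u_0P_ce)\|_{L^\infty}\leq Ct^{-1/2},
\]
and Lemma \ref{lem:mid} gives \eqref{goal}.

\emph{Case 3: $t\leq T$.} Let $V$ be defined by the first integral in \eqref{Mphys} with $F$ in place of $\Pi F$, so that $|VF(x)|\leq\int_{-\infty}^x|F|$. Let $W=M-V=-V(\Id-\Pi)$. Since $\mu\geq1/(2\sqrt T)$, \eqref{M1} shows that $\|W\|_{X\to L^\infty}\leq C_T$. By \eqref{LS} and Gronwall's lemma,
\[
\|e\|_{L^\infty}\leq \ee^{\|u_0\|_{L^1}}\left(Ct^{-1/2}+\|W(u_0e)\|_{L^\infty}\right).
\]
We write $u_0=u_1+u_2$, with $\hat u_1\in C_c^\infty(-\Lambda,\Lambda)$ for some $\Lambda$ and $\ee^{\|u_0\|_{L^1}}C_T\|u_2\|_X\leq1/2$. The contribution of $u_2$ is absorbed by the left side. Since $WF$ depends only on the negative frequencies of $F$, we have $W(u_1e)=W(u_1e_\Lambda)$, where $e_\Lambda=\mathbf 1_{[0,\Lambda]}(D)e$. By \eqref{sob} and \eqref{rep}, $e$ is uniformly bounded in $H^{-1}$, so $e_\Lambda$ is uniformly bounded in $L^\infty$. Hence $\|e\|_{L^\infty}\leq C(t^{-1/2}+1)$. Together with \eqref{sol}, this proves \eqref{goal} for $t\leq T$.
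\end{proof}

\section{Proof of the decay of the remainder}\label{sec:decay}
We first show that the continuous spectral part is smaller in the region where the solitons travel. The argument is a quantitative form of the one used for the soliton limit in \cite{GGM1}.

\begin{lemma}\label{lem:ell}
Let $c>0$. For $f\in\Dom(G)$, $t>0$ and $x\geq ct$,
\[
|\Omega_tP_cf(x)|\leq C(tx)^{-1/2}\left(\|f\|+\|Gf\|\right).
\]
If $N=0$, the constant depends only on $c$ and on an upper bound for $\|u_0\|$.
\end{lemma}

\begin{proof}
Since $\varphi_j\in\Dom(G)$, we may assume that $f=P_cf$ and $\|f\|+\|Gf\|=1$. Let $\kappa=x/(2t)\geq c/2$. As $L\geq0$ on $\operatorname{Ran}P_c$, there is $h\in H^1_+\cap\operatorname{Ran}P_c$ with $(L+\kappa)h=f$ and $\|h\|\leq1/\kappa$. Lemma \ref{lem:comm} gives
\[
|I_+(h)|\leq C/\kappa,\qquad\|(L+\kappa)Gh\|\leq C .
\]
Hence $\|P_cGh\|\leq C/\kappa$, and $|\langle Gh,\varphi_j\rangle|\leq C/\kappa$ by \eqref{ibp}. It follows that $\|Gh\|\leq C/\kappa$ and $\|Gh\|_{H^1}\leq C$. For $z=x+iy$, identity \eqref{basic} reads
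\[
2t\,\Omega_tf(z)=\Omega_t(Gh)(z)-iy\,\Omega_th(z)-\frac{I_+(h)}{2i\pi}.
\]
We apply \eqref{sob} and let $y\to0$ to get $2t|\Omega_tf(x)|\leq C\kappa^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The assertions on $\lambda_j$ and $p_j$ were proved in Section \ref{sec:disp}. Let $\alpha_j=\langle\Pi u_0,\varphi_j\rangle$, so that $\Pi u_0=P_c\Pi u_0+\sum_j\alpha_j\varphi_j$. By \eqref{Wu}, $\alpha_jI_+(\varphi_j)=2\pi$. Since $\Pi R_p(z)=i/(z+p)$, the explicit formula and \eqref{sol} give
\[
\Pi v(t,z)=\Omega_tP_c\Pi u_0(z)+\sum_j\frac{\alpha_j\,\Omega_t(G\varphi_j+p_j\varphi_j)(z)}{z+2t\lambda_j+p_j}.
\]
By the choice of $p_j$, we have $G\varphi_j+p_j\varphi_j=P_cG\varphi_j+\sum_{k\neq j}\langle G\varphi_j,\varphi_k\rangle\varphi_k$. For $k\neq j$,
\[
(1+|z+2t\lambda_j|)(1+|z+2t\lambda_k|)\geq c\,(1+t+|z|).
\]
Using the bound in \eqref{sol}, we infer
\begin{equation}\label{rem}
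|\Pi v(t,z)|\leq|\Omega_tP_c\Pi u_0(z)|+C\sum_j|\Omega_tP_cG\varphi_j(z)|+\frac C{1+t+|z|}.
\end{equation}
Now \eqref{decay} follows from Theorem \ref{thm:disp} and \eqref{PiL1}.

Assume next that $\jx u_0\in L^2$, and take $\delta=1/4$. In view of \eqref{decay}, we have to prove that $|\Pi v(t,x)|\leq Ct^{-1/4}x^{-1/2}$ for $x\geq\sqrt t\geq1$. We have $\Pi u_0\in\Dom(G)$. By \eqref{comm}, $(L-\lambda_j)G\varphi_j\in\Dom(G)$, so $G\varphi_j\in\Dom(G)$ by Lemma \ref{lem:comm}. For $x\geq\mu_0t$, Lemma \ref{lem:ell} and \eqref{rem} then give the stronger bound $C(tx)^{-1/2}$.

For $\sqrt t\leq x\leq t$ and $\Re z=x$, \eqref{K} shows that $|e^0(y)|\leq C/x$ when $y\leq x/2$. On $y\geq x/2$, we use $|e^0|\leq Ct^{-1/2}$ and the Cauchy--Schwarz inequality. We obtain, with absolute constants,
\begin{equation}\label{ue0}
\|u_0e^0\|_X\leq C\|\langle\cdot\rangle u_0\|\left(x^{-1}+t^{-1/2}x^{-3/8}\right)\leq C\|\langle\cdot\rangle u_0\|\,t^{-1/4}x^{-1/2}.
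\end{equation}
If $\sqrt t\leq x<\mu_0t$ and $\Im z$ is small, then $\mu\leq\mu_0$. So \eqref{low1} with $f_0=0$ gives $|\Pi u(t,z)|\leq C\|u_0e^0\|_X$. In this region $\Pi v-\Pi u=O(1/t)$, and \eqref{wdecay} follows.
\end{proof}

\section{Proof of the asymptotic formulas and of the small data dichotomy}\label{sec:asy}
\begin{proof}[Proof of Theorem \ref{thm:asy}]
We begin with $\beta$. By Lemma \ref{lem:mid} with $a=0$, the functions $\psi_\lambda$ are uniformly bounded for $\lambda\geq c>0$. Lemmas \ref{lem:seq} and \ref{lem:Jost} then show that $\beta$ is continuous on $(0,\infty)$. The third case of Lemma \ref{lem:seq} and the Riemann--Lebesgue lemma show that $\beta(+\infty)=0$. Finally, \eqref{low1} with $f=\ee^{i\lambda x}$ and $f_0=1$ gives $\beta(\lambda)=O(1/|\log\lambda|)$ as $\lambda\downarrow0$.

To prove \eqref{asy}, we fix $0<c<\mu_0$ and consider three regions.

\emph{The region $x\geq ct$.} For $f\in C_c^\infty$, Lemma \ref{lem:ell} shows that $\sqrt t\,\Omega_tP_c\Pi f\to0$ uniformly in this region. By Theorem \ref{thm:disp} and density, the same is true for $f\in L^1\cap L^2$. So $\Pi v=o(t^{-1/2})$ by \eqref{rem} and \eqref{PiL1}.

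\emph{The region $|x|\leq ct$.} Here $\Pi v-\Pi u=O(1/t)$. By \eqref{lowu} and the behaviour of $\beta$ at $0$, the error in \eqref{asy} is at most $Ct^{-1/2}/|\log c|$ for large $t$, with $C$ independent of $c$.

\emph{The region $x\leq-ct$.} Again $\Pi v-\Pi u=O(1/t)$. Let $t_n\to\infty$ and $x_n=-2t_n\nu_n$, where $\nu_n\to\lambda\in[c/2,+\infty]$ and $\Pi u(t_n)$ has a boundary value at $x_n$. We take $z_n=x_n+iy_n$, with $0<y_n\leq1$ so small that replacing $x_n$ by $z_n$ changes $\sqrt{t_n}\,\Pi u(t_n,x_n)$ by $o(1)$, and changes $\sqrt{t_n}\,e^0$ by $o(1)$ locally uniformly. We set
\[
h_n=\sqrt{4\pi t_n}\;\ee^{i\pi/4}\ee^{-it_n\nu_n^2}\,\Omega_{t_n}^*k_{z_n}.
\]
This sequence is bounded in $L^\infty$ by \eqref{goal} and \eqref{sol}. By \eqref{LS}, \eqref{Kfull} and \eqref{K},
\[
h_n-M_{a_n,\zeta_n}(u_0h_n)-\ee^{i\nu_nx}\to0\quad\text{pointwise}.
\]
Lemma \ref{lem:seq} gives $\int u_0\overline{h_n}-\beta(\nu_n)\to0$ along a subsequence. Indeed, both terms tend to $\beta(\lambda)$ if $\lambda<\infty$, and both tend to $0$ if $\lambda=\infty$. By \eqref{rep}, this is \eqref{asy} at $(t_n,x_n)$. Since the sequence was arbitrary, \eqref{asy} holds uniformly in this region.

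Letting $c\to0$, we obtain \eqref{asy}. We have $v=2\Re\Pi v$, and the phase $t\lambda^2$ runs through a full period on any fixed interval of $(0,\infty)$ when $t$ is large. As $\beta$ is continuous, \eqref{lim} follows.

Finally, for $|x|\leq A\sqrt t$, the number $\mu$ is comparable to $t^{-1/2}$, so $|\log\mu|=\frac12\log t+O(1)$. The last two assertions follow from \eqref{lowu} and the description of $\sigma$ in Lemma \ref{lem:low}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:small}]
We take $\delta=1/4$. All constants in this proof are absolute. Consider the equation $h=f+M(u_0h)$ in $Y$. If $\mu\geq1$, then \eqref{M1} and the smallness of $u_0$ give
\begin{equation}\label{smallhigh}
\|u_0h\|_X\leq2\|u_0f\|_X .
\end{equation}
In particular, there is no eigenvalue $\lambda\leq-1$.

If $\mu\leq1$, we repeat the proof of Lemma \ref{lem:low} with $B_0F=g*F$ and $BF=MF-\Gamma\int F$. The inverses $Q_0$ and $Q$ are now given by Neumann series, and \eqref{rank1} holds with $\Gamma$ in place of $\Gamma-i$. We have
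\[
m_0=\int u_0+O(\eps^2),\qquad m=m_0+O(\eps^2\mu^\theta),\qquad\Delta=1-\Gamma m=1-\frac{m_0}{2\pi}|\log\mu|+O(\eps).
\]
Since the kernel $g(x-y)$ is Hermitian, $m_0$ is real.

Assume that $m_0\leq0$. Then $|\Delta|\geq1/2$ for all $\mu\leq1$, so there is no negative eigenvalue. Together with \eqref{smallhigh}, this also gives $|\Pi u(t,z)|\leq C\|u_0e^0\|_X$ for all $t$ and $z$. Now \eqref{IT} follows from \eqref{K} if $x\leq\sqrt t$, from \eqref{ue0} if $\sqrt t\leq x\leq t$, and from Lemma \ref{lem:ell} if $x\geq t$.

Assume that $m_0>0$. For $(a,\zeta)=(0,-\kappa)$ with $0<\kappa\leq1$, the kernel of $B$ is Hermitian and $\Gamma$ is real. So $\Delta$ is a real continuous function of $\kappa$. It is positive at $\kappa=1$ and tends to $-\infty$ as $\kappa\to0$. At a zero of $\Delta$, the function $h=Q1\neq0$ satisfies $h=(D+\kappa)^{-1}\Pi(u_0h)$. Hence $N\geq1$.

If $N\geq2$, then for $\kappa=|\lambda_2|<1$ we have $\langle(D+\kappa)f,f\rangle\leq\int|u_0||f|^2$ on the span of $\varphi_1$ and $\varphi_2$. By the Birman--Schwinger principle, $|u_0|^{1/2}M_{0,-\kappa}|u_0|^{1/2}$ has at least two eigenvalues in $[1,\infty)$, counted with multiplicity. But by Lemma \ref{lem:kernel}, it is the sum of a rank one operator and an operator of Hilbert--Schmidt norm $O(\eps)$. Therefore $N=1$.

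Finally, we take $a=0$ and $\zeta=\lambda:=\exp(-\gamma-2\pi/m_0)$. Then $\Gamma=1/m_0+i/2$ and $\lambda^\theta\leq Cm_0^3$, so that
\[
\overline{\beta(\lambda)}=\frac1\Delta\int u_0\,Q(\ee^{i\lambda x})=\frac{m_0+O(m_0^3)}{-im_0/2+O(m_0^2)}=2i+O(\eps).
\]
Since $2/\sqrt\pi>1$, the lower bound follows from \eqref{lim}. The last assertion follows from $m_0=\int u_0+O(\eps^2)$.
\end{proof}

\section{Final comments and open problems}\label{sec:final}
1. The weight $\jx^\delta$ enters through the logarithmic growth of the free kernel and through the analysis of the threshold. For the linearized equation, $u_0\in L^1$ is enough. We do not know whether \eqref{decay} holds for $u_0\in L^1\cap L^2$ when $L_{u_0}\geq0$.

\medskip\noindent
2. The constant in \eqref{decay} comes from compactness arguments. By Corollary \ref{cor:small}, it does not tend to $0$ with the norm of $u_0$. It would be interesting to bound it in terms of $\|u_0\|_{X_\delta}$ and the eigenvalues.

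\medskip\noindent
3. The explicit formula for the continuum Calogero--Moser models involves the same free resolvent. One may try to use the method of Section \ref{sec:disp} to remove the small mass assumption in \cite{KLMV}, at least in the defocusing case.

\appendix
\section{Appendix}
Here we prove Lemma \ref{lem:kernel}. We write $E=E_{a,\zeta}$, and we note the scaling relation $\Phi_{a,\zeta}(d)=\Phi_{a/\mu^2,\zeta/\mu}(\mu d)$.

\begin{lemma}\label{lem:A1}
For every $S>0$, we have $\big|\int_0^SE(r)\,dr\big|\leq C(S/\mu)^{1/2}$.
\end{lemma}

\begin{proof}
By scaling, we may assume that $\mu=1$. The bound is clear if $S\leq1$ or $\Im\zeta\geq1/2$. Otherwise $\sqrt a+|\Re\zeta|\geq1/2$. If $a\geq1/(16S)$, Theorem \ref{thm:osc} gives the bound $Ca^{-1/2}$. If $a<1/(16S)$, then $|\Re\zeta-2ar|\geq1/8$ on $[0,S]$, and Theorem \ref{thm:osc} gives the bound $C$.
\end{proof}

By integration by parts, the integrals defining $\Phi_{a,\zeta}(d)$ and
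\[
\Gamma(a,\zeta):=\frac i4+\frac1{2\pi}\int_0^1\frac{E(r)-1}r\,dr+\frac1{2\pi}\int_1^\infty\frac{E(r)}r\,dr
\]
converge at infinity, locally uniformly in $(a,\zeta)$. So both are continuous in $(a,\zeta)$. We have $\Gamma(a,\zeta)=\Gamma(a/\mu^2,\zeta/\mu)+\frac1{2\pi}\log\frac1\mu$, and the first term is bounded. The value of $\Gamma(0,\lambda)$ follows from the classical sine and cosine integrals.

\begin{lemma}\label{lem:A2}
For $d\neq0$,
\[
\Phi_{a,\zeta}(d)=\frac1{2\pi}\log_+\frac1{\mu|d|}+O(1),\qquad\Phi_{a,\zeta}(d)=\Gamma(a,\zeta)+g(d)+O\big((\mu|d|)^\theta\big).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu=1$. For $|d|\leq1$, we write
\[
2\pi\Phi_{a,\zeta}(d)=\log\frac{2-d}{|d|}+i\pi\mathbf 1_{d>0}+\int_0^2\frac{E(r)-1}{r-d-i0}\,dr+\int_2^\infty\frac{E(r)}{r-d}\,dr .
\]
The function $(E-1)\mathbf 1_{[0,2]}$ is uniformly Lipschitz on $(-\infty,2)$, so its Cauchy integral is uniformly $\frac12$-H\"older on $[-1,1]$. The last integral is uniformly Lipschitz in $d$. Thus $\Phi_{a,\zeta}(d)=\Gamma+g(d)+O(|d|^{1/2})$.

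It remains to show that $\Phi_{a,\zeta}(d)=O(1)$ for $|d|\geq1$. Lemma \ref{lem:A1} and an integration by parts control the whole integral if $d\leq-1$, and the part $r\geq2d$ if $d\geq1$. The remaining part is
\[
i\pi E(d)+\mathrm{p.v.}\!\int_{-d}^dE(d+s)\frac{ds}s .
\]
We can replace the modulus $\ee^{-(d+s)\Im\zeta}$ by $\ee^{-d\Im\zeta}$ at a bounded cost, because
\[
\sup_{b\geq0}\int_{-1}^1\big|\ee^{-b(1+s)}-\ee^{-b}\big|\frac{ds}{|s|}<\infty .
\]
The Stein--Wainger bound completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:kernel}]
Let $\mu_x=\sqrt a+|\zeta+2ax|$. Since $|\mu_x-\mu|\leq2a|x|$,
\begin{equation}\label{mux}
\max(\mu_x/\mu,\ \mu/\mu_x)\leq1+2\sqrt a\,|x| .
\end{equation}

1. We set $\ell(x)=\frac1{2\pi}\log_+\frac1{\mu_x\jx}$. If $a\geq1$, then $\ell=0$. If $a\leq1$, then $3\mu_x\jx\geq\mu$ by \eqref{mux}. This gives the bound on $\ell$. By Lemma \ref{lem:A2},
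\[
|M_{a,\zeta}(x,y)-\ell(x)|\leq C+\Big|\log\frac{|x-y|}{\jx}\Big|\leq C\omega(x,y).
\]
Since $\log_+(1/|\cdot|)\in L^2$, \eqref{M1} follows.

2. Let $\mu\leq1$. By Lemma \ref{lem:A2} and \eqref{mux},
\[
|M_{a,\zeta}(x,y)-\Gamma(a,\zeta+2ax)-g(x-y)|\leq C(\mu_x|x-y|)^\theta\leq C\mu^\theta\jx^{2\theta}\jy^\theta .
\]
For $a>0$ and $\Im\zeta>0$, Theorem \ref{thm:osc} gives $\partial_\zeta\Gamma=\frac i{2\pi}\int_0^\infty E\,dr=O(a^{-1/2})$. Using also continuity, the size of $\Gamma$ and \eqref{mux}, we get
\[
|\Gamma(a,\zeta+2ax)-\Gamma(a,\zeta)|\leq C\min\big(\sqrt a\,|x|,\ \log(2+\sqrt a\,|x|)\big)\leq C(\mu|x|)^\theta .
\]

3. Continuity was proved above. Let $d=x-y$ and $\tilde E=E_{a,\zeta+2ax}$. If $d>0$, we choose $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $d$. If $d<0$, we take $\chi=0$. Then
\[
M_{a,\zeta}(x,y)=i\,\Pi(\chi\tilde E)(d)+\frac1{2\pi}\int_0^\infty\frac{1-\chi(r)}{r-d}\tilde E(r)\,dr .
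\]
The last term is $O(\mu_x^{-1/2})$ by Lemma \ref{lem:A1} and an integration by parts. Moreover, $\chi\tilde E=\ee^{i\lambda r}\tilde\chi$, where $\tilde\chi\to\chi$ in $C_c^\infty$. Hence $\Pi(\chi\tilde E)(d)-\mathbf 1_{\lambda>0}\chi(d)\ee^{i\lambda d}\to0$ as $\lambda\to\pm\infty$.
\end{proof}

\end{document}
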